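\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\W}{\mathcal W}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Vst}{\mathcal V^{\mathrm{st}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[A converse to the non-crossing rule]{A Converse to the Non-Crossing Rule for the Laplace--Beltrami Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the metrics with a multiple Laplace eigenvalue are distributed in the space of Riemannian metrics on a closed manifold. By the non-crossing rule, a generic family with fewer than $\frac{m(m+1)}2-1$ parameters has no eigenvalue of multiplicity $m$.

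We prove a converse on the open set of metrics with an elliptic closed geodesic. Every $C^\infty$ neighborhood of such a metric contains, for every $m$ and every sufficiently large $k$, a metric whose $k$th eigenvalue has multiplicity exactly $m$ and satisfies the Strong Arnold Hypothesis. Hence in a generic family of such metrics with at least $\frac{m(m+1)}2-1$ parameters, multiplicity $m$ occurs at a dense set of parameter values. Metrics with unbounded multiplicities are also dense in this open set. Finally, we show that the Strong Arnold Hypothesis always holds in multiplicity seven, answering a question of Greilhuber and Kepplinger.
\end{abstract}

\maketitle

\section{Introduction}

Von Neumann and Wigner \cite{vNW} observed that it takes two parameters to make two eigenvalues of a real symmetric operator meet. Arnold \cite{Arn72} predicted that in natural families of differential operators an $m$-fold eigenvalue requires
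\[
 c(m)=\tfrac{m(m+1)}2-1
\]
parameters. The transversality property behind this count is the \emph{Strong Arnold Hypothesis} (SAH) of Colin de Verdi\`ere \cite{CdV88}. For the Laplace--Beltrami operator, Uhlenbeck \cite{Uhl} proved that generic one-parameter families of metrics have simple spectrum. Greilhuber and Kepplinger \cite{GK} proved that the SAH fails only in infinite codimension, and deduced that generic families with fewer than $c(m)$ parameters avoid multiplicity $m$.

These theorems say that $c(m)$ parameters are necessary. They leave open whether $c(m)$ parameters are \emph{sufficient}: they would hold vacuously on an open set of metrics all of which had simple spectrum. The expectation, going back to the study of ``diabolical points'' by Berry and Wilkinson \cite{BW}, is that degeneracies become abundant as one moves up the spectrum. In this paper we prove this, for all multiplicities, near every metric with an elliptic closed geodesic.

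The constructions of high multiplicities known to us rely on symmetry or on a drastic deformation of the geometry. The second method is due to Colin de Verdi\`ere \cite{CdV87}, who prescribed any finite part of the spectrum in dimension at least three; see also Lohkamp \cite{Loh} and, for Euclidean domains, Chen, Long and Zhang \cite{CLZ}. Boulard \cite{Bou} recently used surgery to produce small spectral gaps near any planar domain in a Hausdorff topology, and pointed out that smooth topologies call for a different mechanism.

\emph{Approximate} degeneracies have a long history. Arnold \cite{Arn72}, Lazutkin \cite{Laz} and Colin de Verdi\`ere \cite{CdV77} attached quasimodes to invariant tori, and Shnirelman \cite{Shn} showed that time reversal then produces pairs of eigenvalues at distance $O(k^{-\infty})$. Arnold's point in \cite{Arn72} was that quasimodes need not be close to eigenfunctions, because unknown eigenvalues may lie arbitrarily near. Gomes and Hassell \cite{GH} control this effect for almost all parameter values. Multiple eigenvalues occur on a null set of parameters, and we will have to produce them with no information on the rest of the spectrum.

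\subsection{Main results}

Throughout, $M$ is a closed connected manifold of dimension $n\ge2$ and $\mathcal G(M)$ is its space of smooth metrics, with the $C^\infty$ topology. Let $0=\mu_0<\mu_1\le\mu_2\le\dots$ be the eigenvalues of $-\Delta_g$, and put
\[
 \mathcal V_{m,k}=\{g:\ \mu_{k-1}<\mu_k=\dots=\mu_{k+m-1}<\mu_{k+m}\}.
\]
A positive eigenvalue with eigenbasis $u_1,\dots,u_m$ is \emph{conformally stable} if the products $u_iu_j$, $i\le j$, are linearly independent. By Besson's criterion (\cite{Bes}, \cite[Theorem 1.1]{GK}), this is the SAH for conformal variations, and it implies the SAH for all variations. Let $\Vst_{m,k}\subset\mathcal V_{m,k}$ be the set where $\mu_k$ is conformally stable. It is a submanifold of codimension $c(m)$.

\begin{definition}
A prime closed geodesic is \emph{elliptic} if its linearized Poincar\'e map has $2n-2$ distinct eigenvalues of modulus one. We write $\mathcal E(M)\subset\mathcal G(M)$ for the set of metrics having an elliptic closed geodesic.
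\end{definition}

The set $\mathcal E(M)$ is $C^2$-open. It is nonempty for every $M$, since $M$ contains a tube $S^1\times D^{n-1}$, which can be given a metric $(1-\sum a_j^2x_j^2)\,ds^2+dx^2$ near its core.

\begin{theorem}\label{thm:main}
Let $g$ lie in the closure of $\mathcal E(M)$ and let $m\ge1$. There are metrics $g_k\in\Vst_{m,k}$, defined for all sufficiently large $k$, such that $g_k\to g$ in $C^\infty$. For $g$ in an open and dense subset of $\mathcal E(M)$, they can be chosen conformal to $g$.
\end{theorem}

Thus, for each $m$, all but finitely many of the strata $\mathcal V_{m,k}$ pass through any given nonempty open subset of $\mathcal E(M)$. It follows that Arnold's number $c(m)$ is an exact threshold.

\begin{theorem}\label{thm:families}
Let $N$ be a compact manifold. A residual set of families $(g_t)_{t\in N}$ in $C^\infty(N,\mathcal E(M))$ has the following property. For every $m\ge2$, the set of $t$ for which $\Delta_{g_t}$ has an eigenvalue of multiplicity $m$ is empty if $\dim N<c(m)$, and dense in $N$ if $\dim N\ge c(m)$.
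\end{theorem}

The first alternative is \cite[Theorem 1.4]{GK}. For $m=2$, the second says that diabolical points are dense in a generic two-parameter family. We can also impose infinitely many degeneracies at once.

\begin{theorem}\label{thm:infinite}
Let $m_1,m_2,\dots$ be any sequence of positive integers. The metrics having an increasing sequence of conformally stable eigenvalues with multiplicities $m_1,m_2,\dots$ are $C^\infty$-dense in $\mathcal E(M)$. In particular, metrics with unbounded multiplicities are dense in $\mathcal E(M)$.
\end{theorem}

On surfaces the scope of these theorems is known quite precisely. Contreras and Mazzucchelli \cite[Theorem A]{CM} proved that every metric in a $C^2$-open and dense set is Anosov or has a closed geodesic with multipliers on the unit circle. For bumpy metrics, which are dense, these multipliers differ from $\pm1$. The sphere and the torus carry no Anosov metrics, so we obtain the following.

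\begin{corollary}
On $S^2$ and on $T^2$, Theorems \ref{thm:main}--\ref{thm:infinite} apply to a $C^2$-open and $C^2$-dense set of metrics. Every metric on these surfaces is a $C^2$-limit of smooth metrics with unbounded multiplicities.
\end{corollary}

We do not prove density near Anosov metrics; see Question \ref{q:anosov}. The dynamical hypothesis serves only to produce nearly equal eigenvalues. Making them equal is a separate step, which works for every metric.

\begin{theorem}[Closing lemma for eigenvalues]\label{thm:closing}
Let $g\in\mathcal G(M)$ have orthonormal eigenfunctions $\varphi_j$, and fix $m,\ell,a\in\mathbb N$. Suppose that, for $k$ in an infinite set,
\begin{enumerate}[label=(\alph*)]
\item $\mu_{k+m-1}-\mu_k=O(k^{-\infty})$;
\item there is a point $x_k$ at which every $L^2$-normalized linear combination of $\varphi_k,\dots,\varphi_{k+m-1}$ has an $\ell$-jet of norm at least $k^{-a}$.
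\end{enumerate}
Then there are functions $f_k=O(k^{-\infty})$ in $C^\infty(M)$ such that $e^{2f_k}g\in\Vst_{m,k}$ for all large $k$ in this set.
\end{theorem}

No form of the SAH is assumed here, nor any gap between the cluster and the remaining eigenvalues.

Our last result concerns the exceptions to the SAH. An eigenvalue is \emph{unstable} if the SAH fails for it with respect to all variations of the metric. In \cite{GK} it is shown that this requires multiplicity at least seven, and it is asked whether seven occurs. Eight occurs on flat tori \cite{CdV88}.

\begin{theorem}\label{thm:seven}
Every unstable eigenvalue has multiplicity at least eight.
\end{theorem}

\subsection{Structure of this paper}

Section \ref{sec:reduction} replaces conformal factors by potentials and recalls the reduction to a spectral window. Section \ref{sec:point} contains the main construction: through its second order effect, a smooth and very small potential in a tiny ball can act on the whole window like an arbitrary finite rank ``point interaction''. Section \ref{sec:closing} uses this to prove the closing lemma. In Section \ref{sec:dense} we tune quasimodes on $m$ different KAM tori to a common energy and prove Theorems \ref{thm:main}--\ref{thm:infinite}. Section \ref{sec:low} contains the proof of Theorem \ref{thm:seven} and some questions. A lemma on quadratic maps is proved in the appendix.

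\subsection{Preliminaries}\label{sec:prelim}

Functions are real unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm or the corresponding operator norm. We write $\Sym_m$ for the real symmetric $m\times m$ matrices and $\B$ for their closed unit ball. The frequency $\lambda$ runs through a sequence tending to infinity. Constants do not depend on $\lambda$, other objects may, and assertions are made for large $\lambda$.

An elliptic closed geodesic is of \emph{twist type} if its rotation angles $\theta_j$ have no resonance of order at most four and the matrix $(B_{jl})$ in the Birkhoff normal form
\[
 z_j\mapsto z_j\exp i\Big(\theta_j+\sum_lB_{jl}|z_l|^2\Big)+O(|z|^4),\qquad z\in\mathbb C^{n-1},
\]
of its Poincar\'e map is invertible. The set $\mathcal T(M)$ of metrics with such a geodesic is open. It is dense in $\mathcal E(M)$ by the theorem of Klingenberg and Takens \cite{KT}.

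We use the KAM theorem in the following form (\cite[Appendix 8]{Arn89}, \cite{Pos}, \cite{Laz}). Given $r>0$, a Poincar\'e map of twist type has, for small $\epsilon$, a smooth invariant torus $\mathbb T_\epsilon$ on which it is smoothly conjugate to a Diophantine rotation, and $\epsilon^{-1}\mathbb T_\epsilon$ converges in $C^1$ to $\{|z_1|=\dots=|z_{n-1}|=r\}$ as $\epsilon\to0$. The return time on $\mathbb T_\epsilon$ is cohomologous to a constant. Its orbits therefore fill a \emph{Diophantine torus}: an invariant Lagrangian torus $\Lambda\subset S^*M$ with angle coordinates $\phi$ in which the Hamilton field of $|\xi|^2$ is $\omega\cdot\partial_\phi$, with $\omega\in\R^n$ Diophantine.

\section{Reduction to a finite dimensional problem}\label{sec:reduction}

Fix a metric $g$ and write $\Delta=\Delta_g$.

\subsection{Conformal factors as potentials}

Put $\beta=\frac{n-2}2$. For $g'=e^{2f}g$ and $u=e^{\beta f}v$, integration by parts gives
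\begin{equation}\label{eq:conj}
 \int_M\big(|dv|_{g'}^2-\lambda^2v^2\big)\,d\mathrm{vol}_{g'}
 =\int_M\big(|du|_g^2+\lambda^2(U-1)u^2\big)\,d\mathrm{vol}_g,
\end{equation}
where
\begin{equation}\label{eq:fU}
 U=1-e^{2f}+\lambda^{-2}\big(\beta\Delta f+\beta^2|df|^2\big).
\end{equation}
Hence $\lambda^2$ has the same multiplicity for $-\Delta_{g'}$ and for $-\Delta+\lambda^2U$, and the two operators have equally many eigenvalues below $\lambda^2$. The products of the eigenfunctions are independent for one operator exactly when they are for the other.

\begin{lemma}\label{lem:conformal}
Let $j>\frac n2+1$. For $U$ in a ball about $0$ in $H^j(M)$, independent of $\lambda\ge1$, equation \eqref{eq:fU} has a unique small solution $f_\lambda(U)\in H^j$. It is smooth if $U$ is, and the maps $f_\lambda$ are uniformly bounded in $C^2$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item As $\lambda\to\infty$, $f_\lambda$ converges in $C^1$ to $U\mapsto\frac12\log(1-U)$, as a map from a small ball of $H^{j+2}$ to $H^j$.
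\item If $U_\lambda\to0$ in $C^\infty$, then $f_\lambda(U_\lambda)\to0$ in $C^\infty$, and on each $H^i$, $i\in\mathbb Z$, the derivatives $df_\lambda(U_\lambda)$ are uniformly bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
With $K=2-\lambda^{-2}\beta\Delta$, the equation reads
\[
 f=K^{-1}\big(-U-(e^{2f}-1-2f)+\lambda^{-2}\beta^2|df|^2\big).
\]
The operators $K^{-1}:H^i\to H^i$ and $\lambda^{-2}\beta K^{-1}:H^{i-1}\to H^i$ are uniformly bounded, and $H^{j-1}$ is an algebra. The contraction principle gives the solution and its bounds. Smoothness follows from elliptic regularity, or directly if $\beta=0$. For (i), use the bounds in $H^{j+2}$ to estimate the last term of \eqref{eq:fU}. For (ii), apply the first part for every $j$, and note that the linearization of \eqref{eq:fU} is then $-K(1+o(1))$ on each $H^i$.
\end{proof}

\subsection{The effective Hamiltonian of a spectral window}\label{sec:window}

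From now on
\[
 P=-\Delta+\lambda^2U,\qquad |U|\le1,\qquad U=U_\lambda\text{ bounded in }C^\infty(M).
\]
If $\nu\ge\lambda$ and $w$ lies in the spectral subspace $\{P\le2\nu^2\}$, elliptic estimates give
\begin{equation}\label{eq:bernstein}
 \|w\|_{C^j}\le C_j\nu^{n+j}\|w\|.
\end{equation}
In particular, this subspace has dimension $O(\nu^{2n})$.

For $s\in\mathbb N$ let $\sigma=\lambda^{-s}$, let $\Pi=\Pi_s$ be the spectral projection of $P$ for the window $[\lambda^2-\sigma,\lambda^2+\sigma]$, and let $\W$ be its range. Given $E$ with $|E-\lambda^2|\le\sigma/2$ and a potential $V$ with $|V|\le\sigma/4$, put
\[
 R=(P-E)^{-1}(1-\Pi),\qquad T(V)=V(1+RV)^{-1}=V-VRV+\cdots .
\]
Note that $\|R\|\le2/\sigma$. The Schur complement of $P+V-E$ with respect to $\W\oplus\W^\perp$ is the form $F(w,w')=\ip{(P-E+T(V))w}{w'}$ on $\W$. Its standard properties are as follows.
\begin{enumerate}[label=(F\arabic*)]
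\item The map $w\mapsto\varphi=(1+RV)^{-1}w$ identifies $\ker F$ with $\ker(P+V-E)$.
\item The number of eigenvalues of $P+V$ below $E$ is the negative index of $F$ plus the number of eigenvalues of $P$ below the window.
\item A variation $\dot V$ of the potential gives $\dot F(w,w')=\int_M\dot V\varphi\varphi'$.
\end{enumerate}

\section{Small potentials realize all point interactions}\label{sec:point}

Fix points $x_\lambda\in M$ and normal coordinates $x$ centered at them. Given multi-indices $\alpha_1,\dots,\alpha_m$ of length at most $\ell$, put
\[
 \Phi w=\big(\partial^{\alpha_i}w(0)\big)_{i=1}^m\in\R^m .
\]
By a point interaction we mean a form $\ip{D\Phi w}{\Phi w'}$ with $D\in\Sym_m$.

\begin{proposition}\label{prop:point}
Let $b\in\mathbb N$, let $s>2n+6\ell+b$, and let $A\in\mathbb N$ be sufficiently large in terms of $s$. Put $\kappa=\lambda^{-A}$. For every $E$ with $|E-\lambda^2|\le\sigma/2$ there is a smooth family of potentials $V(D)\in C^\infty(M)$, $D\in\B$, such that for $w,w'\in\W$,
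\begin{equation}\label{eq:point}
 \ip{T(V(D))w}{w'}=\kappa\ip{D\Phi w}{\Phi w'}+\kappa\ip{e(D)w}{w'},\qquad \|e\|_{C^1(\B)}\le\lambda^{-b}.
\end{equation}
Moreover, for some $c=c(n,\ell)$, some $j_0$ independent of $\lambda$, and all $j$,
\begin{equation}\label{eq:size}
 \|V\|_{C^1(\B;C^j)}\le C_j\kappa^{1/2}\lambda^{c(j+1)},\qquad
 \|V\|_{C^1(\B;H^{-j_0})}\le C\kappa\lambda^{c}.
\end{equation}
\end{proposition}

The first order term $\int Vww'$ cannot achieve this in general, because jets of solutions satisfy many quadratic relations. We use the second order term $-VRV$, which also governs the effect of rapidly oscillating potentials \cite{Dro}.

\subsection{The flat model}

Let $B\subset\R^n$ be the open unit ball, $G$ the fundamental solution of the Euclidean operator $-\Delta$, and $\mathcal H$ the space of harmonic polynomials of degree at most $L$. For $y,z\in C_c^\infty(B)$ define symmetric forms on polynomials by
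\begin{align*}
 Q(y)(p,p')&=\iint (yp)(X)\,G(X-X')\,(yp')(X')\,dX\,dX',\\
 \mathcal B(y,z)(p,p')&=\int zpp'\,dX-Q(y)(p,p').
\end{align*}
A zero of a map is \emph{regular} if the derivative there is surjective.

\begin{lemma}\label{lem:model}
Let $\mathcal Y\subset C_c^\infty(B)$ be a subspace of finite codimension. Then $(y,z)\mapsto\mathcal B(y,z)|_{\mathcal H}$, as a map from $\mathcal Y\times C_c^\infty(B)$ to the symmetric forms on $\mathcal H$, has a regular zero.
\end{lemma}

The proof examines the product of Green's function with the kernel of a quadratic relation. That this product defines an operator of infinite rank is the key point of \cite[Section 3]{GK}; compare the rank estimates in \cite{Wen,MS}. In \cite[Section 4.2]{GK} it is shown to be indefinite in the presence of a suitable involution. We need infinitely many directions of each sign.

\begin{proof}
Let $\mathcal F$ be the quotient of the symmetric forms on $\mathcal H$ by the forms $\int zpp'$. It suffices to find a regular zero of the quadratic map $\mathcal Y\to\mathcal F$ induced by $Q$. A nonzero functional on $\mathcal F$ is given by a nonzero polynomial
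\[
 \mathcal A(X,X')=\sum A_{ij}\,p_i(X)p_j(X'),\qquad A_{ij}=A_{ji},\quad p_i\in\mathcal H,\quad\mathcal A(X,X)=0.
\]
By Lemma \ref{lem:quadratic}, it is enough to show that
\[
 Q_{\mathcal A}(y)=\iint y(X)\,G(X-X')\mathcal A(X,X')\,y(X')\,dX\,dX'
\]
takes both signs on every subspace of finite codimension.

Write $\mathcal A(X,X+\eta)=\sum_{i\ge d}\mathcal A_i(X,\eta)$, with $\mathcal A_i$ homogeneous of degree $i$ in $\eta$ and $\mathcal A_d\ne0$. Each $\mathcal A_i$ is harmonic in $\eta$. Comparing lowest order terms in $\mathcal A(X,X+\eta)=\mathcal A(X+\eta,X)$ shows that $d$ is even, and $d>0$ because $\mathcal A$ vanishes on the diagonal. The kernel of $Q_{\mathcal A}$ is that of a pseudodifferential operator with principal symbol
\[
 \mathfrak a(X,\xi)=\mathcal A_d(X,-i\partial_\xi)|\xi|^{-2}=(-1)^{d/2}\,2^d\,d!\;\mathcal A_d(X,\xi)\,|\xi|^{-2d-2}.
\]
Here we used Hobson's formula $h(\partial_\xi)\,\Theta(|\xi|^2)=2^dh(\xi)\Theta^{(d)}(|\xi|^2)$ for a harmonic homogeneous polynomial $h$ of degree $d$.

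Choose $X_0\in B$ with $\mathcal A_d(X_0,\cdot)\ne0$. A spherical harmonic of positive degree has mean zero, so $\mathfrak a(X_0,\cdot)$ takes both signs. Fix $\xi$ with $\mathfrak a(X_0,\xi)\neq0$. For $\chi$ in any finite dimensional space of functions supported near $X_0$,
\[
 2t^{d+2}Q_{\mathcal A}\big(\chi(X)\cos(t\xi\cdot X)\big)\longrightarrow\int\chi^2\,\mathfrak a(X,\xi)\,dX\qquad(t\to\infty).
\]
Thus $Q_{\mathcal A}$ is definite, of either sign, on subspaces of arbitrarily large dimension.
\end{proof}

\subsection{Transplanting the model: Proof of Proposition \ref{prop:point}}

Put $\rho=\lambda^{-3}$, and write $f_\rho(x)=f(x/\rho)$.

\begin{lemma}\label{lem:green}
Let $f\in C_c^\infty(B)$ have vanishing moments up to order $s+3n+6$. Then $\rho^{-n-2}\ip{Rf_\rho}{f_\rho}\to\int f\,(G*f)\,dX$, uniformly in $E$.
\end{lemma}

\begin{proof}
By Taylor's formula and \eqref{eq:bernstein} with $\nu=\lambda^2$, the component of $f_\rho$ in $\{P\le2\lambda^4\}$ has norm $O(\lambda^{-s-3n-7})$. Its contribution is $o(\rho^{n+2})$, both for $R$ and for $K^{-1}$, where $K=P+2\lambda^2\ge\lambda^2$. On $\{P>2\lambda^4\}$ the positive forms $R$ and $K^{-1}$ agree up to a factor $1+O(\lambda^{-2})$. So we may replace $R$ by $K^{-1}$.

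The function $v=G*f$ and its derivatives are $O(|X|^{-3n-6})$ at infinity. Let $\tilde v=\rho^2\chi v_\rho$, with $\chi$ a fixed cutoff to the coordinate chart. In normal coordinates, $\Delta$ differs from the Euclidean Laplacian by $O(|x|^2)\partial^2+O(|x|)\partial$. Hence $K\tilde v=f_\rho+r$, where $\|\tilde v\|=O(\rho^{2+n/2})$ and $\|r\|=O(\lambda^2\rho^{2+n/2})$. Consequently
\[
 \ip{K^{-1}f_\rho}{f_\rho}=\ip{\tilde v}{f_\rho}-\ip{\tilde v}{r}+\ip{K^{-1}r}{r}=\rho^{n+2}\Big(\int fv\,dX+O(\lambda^2\rho^2)\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}]
Put $L=s+2$ and assume $A\ge s+3n+6$. Let $\mathcal Y$ consist of the functions in $C_c^\infty(B)$ whose moments vanish up to order $A+L$. By Lemma \ref{lem:model} there are finite dimensional spaces $\mathcal Y_0\subset\mathcal Y$ and $\mathcal Z_0\subset C_c^\infty(B)$, independent of $\lambda$, such that $\mathcal B|_{\mathcal H}$ restricted to $\mathcal Y_0\times\mathcal Z_0$ has a regular zero. For $(y,z)\in\mathcal Y_0\times\mathcal Z_0$ and polynomials $p,p'$ of degree at most $L$, put
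\[
 \mathcal B_\lambda(y,z)(p,p')=\rho^{-n}\int_M(zpp')_\rho-\rho^{-n-2}\ip{R(yp)_\rho}{(yp')_\rho}.
\]
By Lemma \ref{lem:green} and polarization, the polynomial maps $\mathcal B_\lambda$ converge to $\mathcal B$.

\emph{Step 1: the window on a small ball.} Send a polynomial $p$ of degree at most $L$ to the $(L-2)$-jet at $0$ of $X\mapsto\rho^2\big((P-\lambda^2)p_\rho\big)(\rho X)$. These linear maps converge to the surjective map $p\mapsto-\Delta p$. Hence their kernels $\mathcal H_\lambda$ converge to $\mathcal H$, and they have uniformly bounded right inverses. For a unit vector $w\in\W$, let $p_w$ be the Taylor polynomial of degree $L$ of $w(\rho X)$. Applying \eqref{eq:bernstein} to $w$ and to $(P-\lambda^2)w$, and noting that $(\lambda\rho)^{L+1}=\sigma^2\rho^2$, we find
\begin{equation}\label{eq:taylor}
\begin{gathered}
 |p_w|\le C\lambda^n,\qquad \operatorname{dist}(p_w,\mathcal H_\lambda)\le C\lambda^n\sigma,\\
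 \sup_{X\in B}|w(\rho X)-p_w(X)|\le C\lambda^n\sigma^2\rho^2 .
\end{gathered}
\end{equation}

\emph{Step 2: choice of the potential.} The maps $\Phi_\lambda p=(\rho^{\ell-|\alpha_i|}\partial^{\alpha_i}p(0))_i$ are uniformly bounded and satisfy $\Phi_\lambda p_w=\rho^\ell\Phi w$. By the implicit function theorem at the regular zero, there are a constant $c_0\in(0,1)$ and smooth maps $D\mapsto(y,z)$, uniformly bounded in $C^1(\B)$, such that
\begin{equation}\label{eq:target}
 \mathcal B_\lambda(y,z)(p,p')=c_0\ip{D\Phi_\lambda p}{\Phi_\lambda p'}\qquad(p,p'\in\mathcal H_\lambda).
\end{equation}
Define $\varepsilon>0$ by $\kappa=c_0\varepsilon^2\rho^{n-2+2\ell}$, and put
\[
 V(D)=\rho^{-2}\big(\varepsilon y_\rho+\varepsilon^2z_\rho\big).
\]
The first bound in \eqref{eq:size} is immediate. The second follows because the vanishing moments give $|\int_My_\rho\psi|\le C\rho^{A+L}\|\psi\|_{C^{A+L+1}}$ for smooth $\psi$.

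\emph{Step 3: the errors.} For unit vectors $w,w'\in\W$, expand
\[
 \varepsilon^{-2}\rho^{2-n}\ip{T(V(D))w}{w'}
\]
in powers of $\varepsilon$. By the vanishing moments and \eqref{eq:bernstein}, the term of order $\varepsilon^{-1}$ is $O(\varepsilon^{-1}\lambda^{2n}(\lambda\rho)^A)$. This is $O(\lambda^{2n}\sigma)$, as $\varepsilon\ge\lambda^{-A/2}$. The terms of positive order in $\varepsilon$ sum to $O(\varepsilon\rho^{-n-4}\sigma^{-2})$, which is $O(\sigma)$ if $A$ is large. The term of order zero is
\[
 \rho^{-n}\int_Mz_\rho ww'-\rho^{-n-2}\ip{R(y_\rho w)}{y_\rho w'}.
\]
By \eqref{eq:taylor} and $\|R\|\le2/\sigma$, it equals $\mathcal B_\lambda(y,z)(p_w,p_{w'})+O(\lambda^{2n}\sigma)$. Since $\mathcal B_\lambda$ and $\Phi_\lambda$ are bounded, \eqref{eq:taylor} and \eqref{eq:target} turn this into
\[
 c_0\rho^{2\ell}\ip{D\Phi w}{\Phi w'}+O(\lambda^{2n}\sigma).
\]
Each error is estimated through its multilinear terms in $(y,z,D)$, so its first derivative in $D$ obeys the same bound. We obtain \eqref{eq:point} with $\|e\|_{C^1}=O(\lambda^{2n+6\ell-s})=O(\lambda^{-b-1})$.
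\end{proof}

\section{Narrow clusters can be closed}\label{sec:closing}

Let $P$ be as in Section \ref{sec:window}, with eigenvalues $\mu_0(P)\le\mu_1(P)\le\dots$, and let $k=k(\lambda)$. We make two assumptions.
\begin{enumerate}[label=(H\arabic*)]
\item Both $\mu_k(P)$ and $\mu_{k+m-1}(P)$ are $\lambda^2+O(\lambda^{-\infty})$.
\item There are $u_1,\dots,u_m$, bounded in $L^2$, with $(P-\lambda^2)u_i=O(\lambda^{-\infty})$ in $C^\infty$. There are points $x_\lambda$ and constants $\ell,a_0$ such that, for all $t\in\R^m$, the $\ell$-jet of $\sum t_iu_i$ at $x_\lambda$ has norm at least $\lambda^{-a_0}|t|$.
\end{enumerate}
Under (H2), elliptic estimates bound the Gram matrix of the $u_i$ from below by a power of $\lambda$. So $P$ has at least $m$ eigenvalues within $O(\lambda^{-\infty})$ of $\lambda^2$, and (H1) holds for some $k$.

\begin{proposition}\label{prop:closing}
Assume (H1) and (H2). Let $s$, and then $A$, be sufficiently large, and put $\kappa=\lambda^{-A}$. There are a smooth family of potentials $V^\sharp(D)$, $D\in\B$, satisfying bounds of the form \eqref{eq:size}, and a point $D_*\in\B$ such that:
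\begin{enumerate}[label=(\alph*)]
\item $\lambda^2$ is an eigenvalue of $P+V^\sharp(D_*)$ of multiplicity exactly $m$, with exactly $k$ eigenvalues below it.
\item For a basis $\varphi_i$ of its eigenspace, $\dot D\mapsto\big(\int_M dV^\sharp(D_*)[\dot D]\,\varphi_i\varphi_j\big)_{ij}$ is an isomorphism of $\Sym_m$. In particular, the products $\varphi_i\varphi_j$, $i\le j$, are independent.
\end{enumerate}
Suppose in addition that $O\subset M$ is an open set such that, for every $s$ and all large $\lambda$,
\begin{equation}\label{eq:dark}
 \|1_O\Pi_s\|^2\le\lambda^{2n-s}.
\end{equation}
Let $c'$ be given, and let $s$ and $A$ be large also in terms of $c'$. If $Z(D)$ is any family of smooth potentials supported in $O$ with $\|Z\|_{C^1(\B;C^0)}\le\kappa\lambda^{c'}$, then (a) and (b) hold for $V^\sharp+Z$ and some $D_*\in\B$.
\end{proposition}

The second part is needed only for Theorem \ref{thm:infinite}.

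\begin{proof}
\emph{Step 1: normalization.} The matrix of $\ell$-jets of the $u_i$ has entries $O(\lambda^{n+\ell})$ and least singular value at least $\lambda^{-a_0}$. By the Cauchy--Binet formula, it has an $m\times m$ submatrix whose inverse is bounded by a fixed power of $\lambda$. Let $\Phi$ consist of the corresponding derivatives. For every $s$ we have $(1-\Pi)u_i=O(\lambda^{-\infty})$ in $C^\infty$. Taking combinations of the $\Pi u_i$, we find $w_1,\dots,w_m\in\W$ such that $\Phi w_i$ is the standard basis of $\R^m$ and
\[
 \|w_i\|\le\lambda^a,\qquad\|(P-\lambda^2)w_i\|=O(\lambda^{-\infty}).
\]
The integer $a$ does not depend on $s$ or $A$, and we may assume $a>n(2n+2)$. Put
\[
 \mathcal N=\W\cap\ker\Phi,\qquad b=6a,\qquad\tau=\kappa\lambda^{-4a}.
\]
The space $\mathcal N$ has codimension $m$ in $\W$. It accounts for the unknown nearby eigenvalues.

\emph{Step 2: opening a gap on $\mathcal N$.} Let $k-k'$ be the number of eigenvalues of $P$ below the window. For a potential $Y$, let $\nu_1(Y)\le\nu_2(Y)\le\dots$ be the eigenvalues of the form $P+Y$ restricted to $\mathcal N$, with $\nu_0=-\infty$ and $\nu_{\dim\mathcal N+1}=+\infty$. By (H1) we have $0\le k'\le\dim\mathcal N$, and interlacing gives
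\begin{equation}\label{eq:interlace}
 \nu_{k'}(0)\le\mu_{k+m-1}(P)\le\lambda^2+\tau,\qquad\nu_{k'+1}(0)\ge\mu_k(P)\ge\lambda^2-\tau.
\end{equation}

Let $\chi_1,\dots,\chi_J$ be a partition of unity at scale $\delta=\lambda^{-2n-2}$, with $J=O(\delta^{-n})$ and with partial sums $O(\delta^{-j})$ in $C^j$. Put $Y_i=\tau(\chi_1+\dots+\chi_i)$. By \eqref{eq:bernstein}, the form $\int\chi_iww'$ on $\W$ differs from a form of rank one by at most $C\delta\lambda^{2n+1}\int\chi_i$. If $0<k'<\dim\mathcal N$, interlacing for rank one perturbations gives
\[
 \nu_{k'}(Y_i)\le\nu_{k'+1}(Y_{i-1})+C\tau\lambda^{-1}\textstyle\int\chi_i .
\]
Subtract $\nu_{k'}(Y_{i-1})$ and sum over $i$. The left sides add up to $\tau$, because $Y_J=\tau$. Hence one of the $Y_i$, which we call $Y$, satisfies
\[
 \nu_{k'+1}(Y)-\nu_{k'}(Y)\ge\frac{\tau}{2J}\ge2\tau\lambda^{-a}.
\]
If $k'=0$ or $k'=\dim\mathcal N$, take $Y=0$. Since $0\le Y\le\tau$, \eqref{eq:interlace} allows us to choose $E$ with
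\begin{equation}\label{eq:gap}
 |E-\lambda^2|\le3\tau,\qquad\nu_{k'}(Y)+\tau\lambda^{-a}\le E\le\nu_{k'+1}(Y)-\tau\lambda^{-a}.
\end{equation}

\emph{Step 3: the effective Hamiltonian.} Let $V(D)$ be given by Proposition \ref{prop:point} for this $E$, and put
\[
 V^\sharp(D)=\lambda^2-E+Y+V(D).
\]
It satisfies \eqref{eq:size}, with a larger $c=c(n,\ell)$. Let $F_D$ be the Schur complement of $P+V^\sharp-\lambda^2=P+Y+V-E$. The Neumann series gives $T(Y+V)-Y-T(V)=O(\kappa^{3/2}\lambda^{c+s})$ in $C^1(\B)$. So for large $A$,
\begin{equation}\label{eq:FD}
 F_D(w,w')=\ip{(P+Y-E)w}{w'}+\kappa\ip{D\Phi w}{\Phi w'}+\kappa\ip{\tilde e(D)w}{w'},
\end{equation}
with $\|\tilde e\|_{C^1}\le2\lambda^{-6a}$.

The same formula holds when $Z$ is added. Indeed, $\Pi Z\Pi$ is $O(\kappa\lambda^{c'+2n-s})$ by \eqref{eq:dark}, and the higher order terms containing $Z$ are $O(\kappa^{3/2}\lambda^{c+c'+s})$, both in $C^1(\B)$. The rest of the proof uses only \eqref{eq:FD}, so it covers both parts of the proposition.

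\emph{Step 4: solving for $D$.} The middle term of \eqref{eq:FD} vanishes if one argument lies in $\mathcal N$, and the last term is at most $2\tau\lambda^{-2a}$. By \eqref{eq:gap}, the restriction of $F_D$ to $\mathcal N$ has negative index $k'$ and an inverse of norm at most $2\lambda^a/\tau$. Also $\|(P+Y-E)w_i\|\le5\tau\lambda^a$. Hence there are unique vectors $\psi_i(D)\in w_i+\mathcal N$ which are $F_D$-orthogonal to $\mathcal N$, and $\|\psi_i\|=O(\lambda^{2a})$.

Consider the symmetric matrix $S(D)_{ij}=F_D(\psi_i,\psi_j)=F_D(w_i,\psi_j)$. Since derivatives of $\psi_i$ lie in $\mathcal N$, we have $\dot S_{ij}=\dot F_D(\psi_i,\psi_j)$. Therefore \eqref{eq:FD} gives
\[
 S(D)=\kappa\big(D+O(\lambda^{-a})\big),\qquad dS(D)=\kappa\big(\mathrm{id}+O(\lambda^{-2a})\big).
\]
Thus $D\mapsto D-S(D)/\kappa$ is a contraction of $\B$. At its fixed point $D_*$ we have $S=0$, and $dS$ is invertible. The form $F_{D_*}$ has negative index $k'$, and its kernel is spanned by the $\psi_i$. Now (a) follows from (F1) and (F2), and (b) from (F3).
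\end{proof}

\begin{corollary}\label{cor:closing}
Assume (H1) and (H2), and that $U\to0$ in $C^\infty$. There are potentials $V=O(\lambda^{-\infty})$ in $C^\infty$ such that $e^{2f}g\in\Vst_{m,k}$ for $f=f_\lambda(U+\lambda^{-2}V)$. In particular, $f\to0$ in $C^\infty$.
\end{corollary}

\begin{proof}
Take $V=V^\sharp(D_*)$, letting $A$ tend to infinity sufficiently slowly with $\lambda$. Then apply \eqref{eq:conj} and Lemma \ref{lem:conformal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closing}]
Apply the corollary with $U=0$, $\lambda^2=\mu_k$ and $u_i=\varphi_{k+i-1}$. By Weyl's law $\lambda$ is comparable to $k^{1/n}$, and by Lemma \ref{lem:conformal} $f=O(\lambda^{-\infty})$.
\end{proof}

\section{Metrics with a stable multiple eigenvalue are dense}\label{sec:dense}

In this section $g\in\mathcal T(M)$, and $\gamma$ is a closed geodesic of twist type.

\subsection{Quasimodes with a common energy}

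\begin{lemma}\label{lem:tori}
For every $m$ there are Diophantine tori $\Lambda_1,\dots,\Lambda_m$, arbitrarily close to the orbit of $\gamma$, whose projections $K_i\subset M$ have a common interior point and satisfy $K_i\not\subset K_1\cup\dots\cup K_{i-1}$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a small disc orthogonal to $\gamma$, centered at a point through which $\gamma$ passes only once. We use the unit covectors over $\Sigma$ as a Poincar\'e section. In Birkhoff coordinates, the base point map is $q(z)=q_0(z)+O(|z|^2)$, where $q_0:\mathbb C^{n-1}\to\R^{n-1}$ is real linear with Lagrangian kernel.

The tangent space of $\mathbb T=\{|z_j|=1\}$ at $e^{it}(1,\dots,1)$ is $ie^{it}\R^{n-1}$. It is transverse to the Lagrangian space $\ker q_0$ for all but finitely many $t\in[0,2\pi)$, so $q_0|_{\mathbb T}$ has a regular point. Choose $r_1<\dots<r_m$ so close to $1$ that the maps $q_0|_{r_i\mathbb T}$ take a common value at regular points. Let $\Lambda_i$ be generated by a KAM torus $\mathbb T_{\epsilon,i}$ with $\epsilon^{-1}\mathbb T_{\epsilon,i}\to r_i\mathbb T$ in $C^1$.

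For small $\epsilon$, the maps $q|_{\mathbb T_{\epsilon,i}}$ still take a common value at regular points. As the flow is transverse to $\Sigma$, this value is interior to every $K_i$. Finally $K_i\cap\Sigma=q(\mathbb T_{\epsilon,i})$, and the maximum of $|q|$ on $\mathbb T_{\epsilon,i}$ is $\epsilon(r_i\max_{\mathbb T}|q_0|+o(1))$. This is strictly increasing in $i$.
\end{proof}

\begin{proposition}\label{prop:quasi}
For every $m$ and every neighborhood $\Omega$ of $\gamma$ there are potentials $W=W_\lambda$, bounded in $C^\infty$, such that $-\Delta+\lambda W$ satisfies (H2), with quasimodes that are $O(\lambda^{-\infty})$ in $C^\infty$ outside $\Omega$.
\end{proposition}

\begin{proof}
We follow the construction in \cite{CdV77}, but solve the compatibility conditions by adjusting the potential instead of the eigenvalue. Put $h=1/\lambda$ and $\mathcal P=-h^2\Delta-1+hW$.

For a Diophantine torus $\Lambda$, let $I(\Lambda)$ denote the complex Lagrangian states of order zero on $\Lambda$, with amplitudes bounded in $C^\infty$ as $h\to0$ (see \cite{Dui,CdV77}). Their principal symbols are half-densities with values in a flat unitary line bundle over $\Lambda$, whose holonomy is determined by the actions divided by $h$ and by the Maslov class. On a torus this bundle has a unit section with connection form $i\zeta\cdot d\phi$, where $\zeta=\zeta(h)\in\R^n$ is bounded. Using this section and $|d\phi|^{1/2}$, we regard the symbol $[u]$ of $u\in I(\Lambda)$ as a bounded family in $C^\infty(\Lambda;\mathbb C)$, defined modulo $O(h)$. The symbol calculus states:
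\begin{enumerate}[label=(\roman*)]
\item Every bounded family is a symbol, and $[u]=0$ exactly when $u\in hI(\Lambda)$.
\item $\ip uv=\int_\Lambda[u]\,\overline{[v]}\,d\phi+O(h)$.
\item $\mathcal Pu=hv$ with $v\in I(\Lambda)$ and $[v]=(-i\omega\cdot\partial_\phi+\omega\cdot\zeta+W)[u]$.
\end{enumerate}
Since $\omega$ is Diophantine, $\omega\cdot\partial_\phi$ is continuously invertible on smooth functions of mean zero.

Take the tori of Lemma \ref{lem:tori}, with $K_i\subset\Omega$, and write $\langle\cdot\rangle_i$ for the mean over $\Lambda_i$. Choose smooth functions $\chi_j\ge0$ on $M$ which vanish on $K_1\cup\dots\cup K_{j-1}$ but not identically on $K_j$. The matrix $\langle\chi_j\rangle_i$ is triangular and invertible. So we can prescribe the $m$ means of a combination of the $\chi_j$.

Choose such a combination $W_0$ with $\langle W_0\rangle_i=-\omega_i\cdot\zeta_i$. Solve $\omega_i\cdot\partial_\phi\vartheta_i=-W_0-\omega_i\cdot\zeta_i$ for real $\vartheta_i$, and take $v_i\in I(\Lambda_i)$ with symbol $e^{i\vartheta_i}$. For $W=W_0$, (iii) gives $\mathcal Pv_i\in h^2I(\Lambda_i)$.

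Suppose inductively that $\mathcal Pv_i=h^{j+1}r_i$, with $j\ge1$ and $[r_i]=b_ie^{i\vartheta_i}$. Since $\mathcal P$ is symmetric, $\ip{r_i}{v_i}$ is real. By (ii) we may thus assume that $\langle b_i\rangle_i$ is real. Choose a real combination $W_j$ with $\langle W_j\rangle_i=-\langle b_i\rangle_i$, and solve $i\omega_i\cdot\partial_\phi d_i=b_i+W_j$. Add $h^jW_j$ to $W$, and add to $v_i$ the product of $h^j$ and a state with symbol $d_ie^{i\vartheta_i}$. Then $\mathcal Pv_i\in h^{j+2}I(\Lambda_i)$. Asymptotic summation yields a real $W$, bounded in $C^\infty$, and states with $\mathcal Pv_i=O(h^\infty)$ in $C^\infty$. They are $O(h^\infty)$ away from $K_i$.

Put $u_i=v_i+\bar v_i$. By Sard's theorem, some $x_0\in\bigcap K_i$ is a regular value of all the projections $\Lambda_i\to M$. Let $\xi_{ij}$ be the points of $\Lambda_i$ over $x_0$. Near $x_0$ each $v_i$ is a finite sum of WKB states with nonvanishing amplitudes, so
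\[
 h^{|\alpha|}\partial^\alpha u_i(x_0)=\sum_j\big(c_{ij}(i\xi_{ij})^\alpha+\bar c_{ij}(-i\xi_{ij})^\alpha\big)+O(h),
\]
with $|c_{ij}|$ bounded above and below. The covectors $\pm\xi_{ij}$ are pairwise distinct. Indeed, the $\Lambda_i$ are distinct minimal sets, hence disjoint, and their time reversals lie near the reversed orbit of $\gamma$. For large $\ell$ the vectors $((\pm i\xi_{ij})^\alpha)_{|\alpha|\le\ell}$ are therefore linearly independent. This proves (H2).
\end{proof}

\subsection{Prescribing the index: Proof of Theorems \ref{thm:main} and \ref{thm:families}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g\in\mathcal T(M)$ and put $\lambda^2=\mu_k(g)$. Choose a smooth nonzero function $0\le\chi\le1$ vanishing on a neighborhood $\Omega$ of $\gamma$, and take $W$ from Proposition \ref{prop:quasi}. The operators
\[
 P_t=-\Delta+\lambda W+\lambda^2t\chi,\qquad|t|\le\tfrac12,
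\]
satisfy (H2) uniformly in $t$. So there is $\eta=O(\lambda^{-\infty})$ such that each $P_t$ has at least $m$ eigenvalues within $\eta$ of $\lambda^2$. It follows that every $t$ lies in at least one of the closed sets
\[
 I_+=\{t:\mu_k(P_t)\ge\lambda^2-\eta\},\qquad I_-=\{t:\mu_{k+m-1}(P_t)\le\lambda^2+\eta\}.
\]
By Weyl's law, the number of eigenvalues of $P_t$ below $\lambda^2$ is asymptotic to $k\,\mathrm{vol}(M)^{-1}\int_M(1-t\chi)^{n/2}$. Hence, for each fixed $t>0$, we have $t\in I_+$ and $-t\in I_-$ when $k$ is large. Since intervals are connected, there are $t_k\in I_+\cap I_-$ with $t_k\to0$. The operator $P_{t_k}$ satisfies (H1) and (H2), and Corollary \ref{cor:closing} provides $g_k=e^{2f}g$.

The set of $g$ whose distance to $\Vst_{m,k}$ tends to zero as $k\to\infty$ is closed. As it contains $\mathcal T(M)$, it contains the closure of $\mathcal E(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
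The case $\dim N<c(m)$ is \cite[Theorem 1.4]{GK}. Let $\dim N\ge c(m)$, and let $N'$ be a nonempty open subset of the interior of $N$. The families which meet some $\Vst_{m,k}$ transversally at a point of $N'$ form an open set, by the implicit function theorem.

This set is also dense. Given a family $(g_t)$ and $t_0\in N'$, Theorem \ref{thm:main} lets us add a small tensor, independent of $t$, so that $g_{t_0}\in\Vst_{m,k}$. Choose tensors $h_1,\dots,h_{c(m)}$ spanning a complement to the tangent space of $\Vst_{m,k}$, and functions $\psi_i$ on $N$ vanishing at $t_0$ with independent differentials. For all small $\epsilon\ne0$, the family $g_t+\epsilon\sum\psi_i(t)h_i$ is transverse at $t_0$. Now intersect over all $m$ and a countable base of sets $N'$.
\end{proof}

\subsection{Infinitely many multiplicities: Proof of Theorem \ref{thm:infinite}}

Call finitely many positive eigenvalues of $-\Delta_g$ \emph{jointly stable} if the traceless parts of their first variation matrices can be prescribed simultaneously by a conformal variation. As scaling supplies the trace, each of them is then conformally stable.

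\begin{lemma}\label{lem:step}
Let $g\in\mathcal T(M)$ have a finite jointly stable set of eigenvalues, and let $m\ge1$. There are conformal metrics arbitrarily close to $g$ for which these eigenvalues keep their multiplicities and, together with a new and larger eigenvalue of multiplicity $m$, form a jointly stable set.
\end{lemma}

\begin{proof}
Fix $j>\frac n2+1$. Take the traceless parts of the local defining functions in \cite[Section 2.1]{GK}. They form a smooth submersion $\Psi$ from a neighborhood of $0\in H^j$ to some $\R^d$, which vanishes at $f$ exactly when $e^{2f}g$ keeps the given multiplicities. At a zero $f$, the derivative $d\Psi$ consists of the traceless parts of the matrices
\[
 \int_M\dot f\,(\beta\Delta-2\mu)(v_iv_l),
\]
where the eigenvalue $\mu$, its orthonormal eigenfunctions $v_i$, the Laplacian and the volume are those of $e^{2f}g$. So $d\Psi$ is integration against smooth functions, which stay bounded in $C^\infty$ when $f$ does. It annihilates constants. Put $\Psi_\lambda=\Psi\circ f_\lambda$.

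\emph{Step 1: a monotone curve of admissible potentials.} Since $\gamma$ is nowhere dense, there are $e_1,\dots,e_d\in C_c^\infty(M\setminus\gamma)$ which $d\Psi(0)$ maps to the standard basis. Let $O\Subset M\setminus\gamma$ be an open set containing their supports. Choose a smooth $0\le\chi\le1$ which equals $1$ on $O$ and vanishes on a neighborhood $\Omega$ of $\gamma$. By making $\int(1-\chi)$ small, we make $d\Psi(0)[\chi]$ as small as we wish. Take $W$ from Proposition \ref{prop:quasi}.

By Lemma \ref{lem:conformal}(i), the maps $(t,\theta)\mapsto\Psi_\lambda(\lambda^{-1}W+t\chi+\sum\theta_ie_i)$ converge in $C^1$ near the origin. The limit vanishes at the origin and has derivative $-\frac12(t\,d\Psi(0)[\chi]+\theta)$ there. Hence there are smooth curves
\[
 U_t=\lambda^{-1}W+t\chi+\sum\theta_i(t)e_i,\qquad0\le t\le\lambda^{-1},
\]
which tend to $0$ in $C^\infty$ and satisfy $\Psi_\lambda(U_t)=0$ and $\partial_tU_t\ge\frac12\chi$. Each $P_t=-\Delta+\lambda^2U_t$ satisfies (H2).

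\emph{Step 2: choice of $t$.} We average over $t$ as in Wegner's estimate \cite{Weg}. The eigenvalues of $P_t$ are Lipschitz and nondecreasing in $t$. For almost every $t$, the derivatives of those in the window add up to
\[
 \operatorname{tr}(\Pi_s\,\partial_tP_t)\ge\tfrac12\lambda^2\|1_O\Pi_s\|^2 .
\]
Each eigenvalue travels a distance at most $2\lambda^{-s}$ inside the window, and only $O(\lambda^{2n})$ of them ever enter it. Therefore
\[
 \int_0^{1/\lambda}\sum_{s\ge1}2^{-s}\lambda^s\|1_O\Pi_s\|^2\,dt\le C\lambda^{2n-2}.
\]
Fix $t$ at which the integrand is at most $C\lambda^{2n-1}$, and put $U=U_t$. Then \eqref{eq:dark} holds. Also (H1) holds for some $k$, so Proposition \ref{prop:closing} applies.

\emph{Step 3: restoring the old multiplicities.} The maps $\Psi_\lambda$ are uniformly $C^2$ on a ball of $H^j$. By Lemma \ref{lem:conformal}(ii), $d\Psi_\lambda(U)$ is uniformly bounded on $H^{-j_0}$. Taylor's formula and \eqref{eq:size} give
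\[
 \|\Psi_\lambda(U+\lambda^{-2}V^\sharp)\|_{C^1(\B)}\le C\|V^\sharp\|_{C^1(\B;H^{-j_0})}+C\|V^\sharp\|^2_{C^1(\B;H^j)}\le\kappa\lambda^{c''},
\]
where $c''$ does not depend on $s$ or $A$. The derivative of $\Psi_\lambda$ along the span of the $e_i$ is uniformly invertible. By the implicit function theorem, there is a family $Z(D)$ in this span with
\[
 \Psi_\lambda\big(U+\lambda^{-2}(V^\sharp(D)+Z(D))\big)=0,\qquad\|Z\|_{C^1(\B;C^0)}\le\kappa\lambda^{c''+3}.
\]
The second part of Proposition \ref{prop:closing} now provides $D_*$. The corresponding conformal metric keeps the old multiplicities and has $\lambda^2$ as an eigenvalue of multiplicity $m$. It lies in any given neighborhood of $g$ if $A$ and $\lambda$ are large.

Varying $D$ gives conformal variations in $\ker d\Psi$. By (b) and \eqref{eq:conj}, they realize every first variation matrix of the new eigenvalue. Hence the enlarged set is jointly stable.
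\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
Start with any $g\in\mathcal T(M)$ and the empty set of eigenvalues, and apply Lemma \ref{lem:step} successively with $m=m_1,m_2,\dots$. Consider the following conditions: the metric lies in $\mathcal T(M)$, the clusters constructed so far are separated from their neighbors, and the products of the eigenfunctions of each cluster are independent. These conditions are open. After each step, choose a closed ball of conformal factors on which they hold, for a complete metric on $C^\infty(M)$, and perform all later steps in its interior. If the balls are nested and their radii tend to zero, the metrics converge to a smooth metric as close to $g$ as we wish. Equalities between eigenvalues pass to the limit.
\end{proof}

\section{Low multiplicities and open questions}\label{sec:low}

\subsection{Nonexistence of unstable eigenvalues of multiplicity seven}

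\begin{proof}[Proof of Theorem \ref{thm:seven}]
By Besson's criterion, an unstable eigenvalue gives maps $u:M\to\R^p$ and $v:M\to\R^q$, $p\le q$, whose $p+q$ components are independent eigenfunctions for it. They satisfy $|u|=|v|$ and pull back the Euclidean metrics to the same tensor. It is shown in \cite[Section 4.1]{GK} that $u/|u|$ and $v/|v|$ pull back the round metrics to the same tensor, that $p\ge3$, and that $u/|u|$ has rank at least two on some open set. We show that $p\ne3$.

Suppose $p=3$. On a small open set, $u/|u|$ is a submersion to $S^2$, and $v/|v|$ is constant on its fibers. So $v=F\circ u$ there, where $F$ is an isometric immersion of an open cone in $\R^3$ into $\R^q$, homogeneous of degree one. Let $u_a$ be the derivatives of $u$ along an orthonormal frame. The chain rule gives
\[
 \Delta v=dF(\Delta u)+\sum_ad^2F(u_a,u_a).
\]
Since $dF_u(u)=F(u)=v$, the eigenvalue equations imply $\sum_ad^2F(u_a,u_a)=0$.

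Now $d^2F$ is the second fundamental form of a flat submanifold, and the Gauss equation reads $\ip{d^2F(X,X)}{d^2F(Y,Y)}=|d^2F(X,Y)|^2$. Summing over $X=u_a$ and $Y=u_b$ shows that all $d^2F(u_a,u_b)$ vanish. By homogeneity $d^2F(u,\cdot)=0$ as well. The vectors $u$ and $u_a$ span $\R^3$, so $F$ is linear on an open cone. By unique continuation, the components of $v$ are linear combinations of those of $u$ on all of $M$. This is a contradiction, so $p+q\ge8$.
\end{proof}

\subsection{Open questions}

\begin{question}\label{q:anosov}
Does Theorem \ref{thm:main} hold for every metric, in particular in negative curvature?
\end{question}

By Corollary \ref{cor:closing}, it would suffice to arrange (H1) and (H2) by a small perturbation. Without invariant tori we have no source of quasimodes of this accuracy.

\begin{question}
Can assumption (b) be removed from Theorem \ref{thm:closing}?
\end{question}

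This would require coupling eigenfunctions with essentially disjoint supports at a cost polynomial in $\lambda$.

\begin{question}
Do the analogous density theorems hold for the shapes of Euclidean membranes, the setting of \cite{Arn72}?
\end{question}

\appendix

\section{Regular zeros of quadratic maps}

The following is the infinite index case of a lemma from geometric control theory \cite[Chapter 20]{AS}. We include a short proof.

\begin{lemma}\label{lem:quadratic}
Let $q:\mathcal Y\to\mathcal F$ be a quadratic map between real vector spaces, with $\dim\mathcal F<\infty$. Suppose that for every nonzero $\alpha\in\mathcal F^*$, the form $\alpha\circ q$ takes both signs on every subspace of finite codimension. Then $q$ has a regular zero.
\end{lemma}

\begin{proof}
We use induction on $\dim\mathcal F$, the case $\mathcal F=0$ being trivial. The hypothesis passes to quotients of $\mathcal F$ and to subspaces of finite codimension in $\mathcal Y$.

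Suppose first that $q$ has a zero $y$ with $dq(y)\ne0$. By induction, the induced map $\ker dq(y)\to\mathcal F/\operatorname{Im}dq(y)$ has a regular zero. For $(x,y')\in\mathcal Y\times\ker dq(y)$ we have
\[
 t^{-2}q(y+ty'+t^2x)=dq(y)x+q(y')+O(t).
\]
The right side has a regular zero at $t=0$. By the implicit function theorem on a finite dimensional subspace, it has one for small $t\neq0$, and hence so does $q$.

It remains to show that such a $y$ exists. Suppose not. Let $\mathcal C$ be the intersection of the sets $q(\mathcal Y')$ over all subspaces $\mathcal Y'$ of finite codimension. Since $q(y+y')=q(y)+q(y')$ for $y'\in\ker dq(y)$, the set $\mathcal C$ is a convex cone. Furthermore,
\begin{equation}\label{eq:cone}
 q(y)\ne0\quad\Longrightarrow\quad-q(y)\notin\mathcal C .
\end{equation}
Otherwise we could find a zero $y+y'$ with $y'\in\ker dq(y)$, and $dq(y+y')y=2q(y)\ne0$. In particular $\mathcal C\ne\mathcal F$. This contradicts the hypothesis if $\dim\mathcal F=1$, and in general it gives a nonzero functional $\alpha$ which is nonnegative on $\mathcal C$.

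Let $\dim\mathcal F\ge2$ and $0\ne\xi\in\mathcal F$. By induction, every $\mathcal Y'$ contains a regular zero $y$ of $q$ modulo $\R\xi$. As $dq(y)\ne0$, the value $q(y)$ is a nonzero multiple of $\xi$. The subspaces $\mathcal Y'$ are closed under finite intersections, so $\xi$ or $-\xi$ belongs to $\mathcal C$. Taking $\xi=q(y)$ with $\alpha(q(y))<0$ contradicts \eqref{eq:cone}.
\end{proof}

\begin{thebibliography}{CdV88}

\bibitem[AS04]{AS} A. Agrachev and Yu. Sachkov, \emph{Control Theory from the Geometric Viewpoint}, Springer, 2004.

\bibitem[Arn72]{Arn72} V. I. Arnold, \emph{Modes and quasimodes}, Funct. Anal. Appl. 6 (1972), 94--101.

\bibitem[Arn89]{Arn89} V. I. Arnold, \emph{Mathematical Methods of Classical Mechanics}, 2nd ed., Springer, 1989.

\bibitem[BW84]{BW} M. V. Berry and M. Wilkinson, \emph{Diabolical points in the spectra of triangles}, Proc. Roy. Soc. London A 392 (1984), 15--43.

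\bibitem[Bes89]{Bes} G. Besson, \emph{Propri\'et\'es g\'en\'eriques des fonctions propres et multiplicit\'e}, Comment. Math. Helv. 64 (1989), 542--588.

\bibitem[Bou26]{Bou} V. Boulard, \emph{Generic failure of uniform separation in planar Dirichlet spectra}, arXiv:2607.26224.

\bibitem[CLZ26]{CLZ} Z. Chen, C.-G. Long and S. Zhang, \emph{Arbitrary Dirichlet eigenvalue multiplicities on smooth star-shaped Euclidean domains}, arXiv:2610.39794.

\bibitem[CdV77]{CdV77} Y. Colin de Verdi\`ere, \emph{Quasi-modes sur les vari\'et\'es riemanniennes}, Invent. Math. 43 (1977), 15--52.

\bibitem[CdV87]{CdV87} Y. Colin de Verdi\`ere, \emph{Construction de laplaciens dont une partie finie du spectre est donn\'ee}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 599--615.

\bibitem[CdV88]{CdV88} Y. Colin de Verdi\`ere, \emph{Sur une hypoth\`ese de transversalit\'e d'Arnold}, Comment. Math. Helv. 63 (1988), 184--193.

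\bibitem[CM21]{CM} G. Contreras and M. Mazzucchelli, \emph{Proof of the $C^2$-stability conjecture for geodesic flows of closed surfaces}, arXiv:2109.10704.

\bibitem[Dro18]{Dro} A. Drouot, \emph{Scattering resonances for highly oscillatory potentials}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018), 865--925.

\bibitem[Dui74]{Dui} J. J. Duistermaat, \emph{Oscillatory integrals, Lagrange immersions and unfolding of singularities}, Comm. Pure Appl. Math. 27 (1974), 207--281.

\bibitem[GH22]{GH} S. Gomes and A. Hassell, \emph{Semiclassical scarring on tori in KAM Hamiltonian systems}, J. Eur. Math. Soc. 24 (2022), 1769--1790.

\bibitem[GK23]{GK} J. Greilhuber and W. Kepplinger, \emph{On Arnold's transversality conjecture for the Laplace--Beltrami operator}, arXiv:2312.16939.

\bibitem[KT72]{KT} W. Klingenberg and F. Takens, \emph{Generic properties of geodesic flows}, Math. Ann. 197 (1972), 323--334.

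\bibitem[Laz93]{Laz} V. F. Lazutkin, \emph{KAM Theory and Semiclassical Approximations to Eigenfunctions}, Springer, 1993.

\bibitem[Loh96]{Loh} J. Lohkamp, \emph{Discontinuity of geometric expansions}, Comment. Math. Helv. 71 (1996), 213--228.

\bibitem[MS26]{MS} E. Morozov and E. Shelukhin, \emph{Generic equivariant simplicity of the spectrum of Laplace-type operators with finite symmetry}, arXiv:2611.15832.

\bibitem[NW29]{vNW} J. von Neumann and E. Wigner, \emph{\"Uber das Verhalten von Eigenwerten bei adiabatischen Prozessen}, Phys. Z. 30 (1929), 467--470.

\bibitem[P\"os82]{Pos} J. P\"oschel, \emph{Integrability of Hamiltonian systems on Cantor sets}, Comm. Pure Appl. Math. 35 (1982), 653--696.

\bibitem[Shn75]{Shn} A. I. Shnirelman, \emph{The asymptotic multiplicity of the spectrum of the Laplace operator}, Uspekhi Mat. Nauk 30 (1975), no. 4, 265--266.

\bibitem[Uhl76]{Uhl} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976), 1059--1078.

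\bibitem[Weg81]{Weg} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981), 9--15.

\bibitem[Wen23]{Wen} C. Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198 (2023), 93--230.

\end{thebibliography}

\end{document}
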